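\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\rr}{\mathfrak r}
\newcommand{\tm}{\mathfrak t}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title[Hyperbolic Surfaces with Cantor Spectrum]{Hyperbolic Surfaces with Cantor Spectrum of Zero Hausdorff Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplacian on hyperbolic surfaces of infinite genus whose Fenchel--Nielsen coordinates form a limit-periodic sequence. For a generic such sequence, the spectrum is a Cantor set of zero Hausdorff dimension. Moreover, every positive number lies in a spectral gap of some periodic surface. Consequently, for every $\lambda>0$ there are closed hyperbolic surfaces of unbounded genus whose eigenvalues all belong to one closed set of zero Hausdorff dimension that omits $\lambda$.
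\end{abstract}

\maketitle

\section{Introduction}

The Laplacian of the hyperbolic plane has spectrum $[1/4,\infty)$, and this paper asks how much of this half-line a large surface of curvature $-1$ is forced to inherit. In the familiar situations it inherits everything. The spectrum of a complete hyperbolic surface contains $[1/4,\infty)$ as soon as there is a cusp or a funnel \cite{bo}, and also if there are arbitrarily large embedded discs or arbitrarily short closed geodesics. Likewise, the eigenvalues of closed surfaces become dense in $[1/4,\infty)$ when a geodesic is pinched \cite{ji} or when the surfaces converge to the plane in the sense of Benjamini and Schramm \cite{seven}. The known constructions of gaps, such as those in \cite{bu,hm}, concern the range below $1/4$ and the threshold itself.

Let us say that $\lambda$ \emph{can be gapped} if there are closed hyperbolic surfaces of unbounded genus with no eigenvalue in a fixed neighborhood of $\lambda$. Which numbers can be gapped, and how small can a closed set be if it contains the spectra of such a sequence? These questions belong to Sarnak's program of prescribing the spectra of locally uniform geometries \cite{sa}. For cubic graphs, Koll\'ar and Sarnak \cite{ks} showed that every point of $[-3,3)$ can be gapped and that infinitely many spectra fit into a closed null set. Their tools include a graph substitution that acts on spectra by an explicit polynomial, and nothing of this kind is available for surfaces. As far as we know, both questions have been open for surfaces, as has the existence of a non-compact complete hyperbolic surface with nowhere dense spectrum. We settle these problems here.

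More is known when the curvature is allowed to vary. Lott \cite{lo} found manifolds of finite volume, with curvature close to $-1$, whose spectra have infinitely many gaps. Post \cite{po} and Schoen and Tran \cite{st} produced any finite number of gaps on manifolds of bounded geometry. These constructions rely on local changes of the curvature, which are not at our disposal.

Our starting point is instead a device from the theory of limit-periodic Schr\"odinger operators. Avila \cite{a} perturbs a periodic potential in finitely many ways, so that each energy lies in a gap for one of the perturbations, and then strings together long blocks of them. The bands of the resulting operator are exponentially short in terms of the period. Damanik and Gan \cite{dg} used this to obtain spectra of zero Hausdorff dimension. The device has since been carried over to other one-dimensional operators \cite{dfl,efgl}; see \cite{df} for a survey, and \cite{bs} for recent work on null spectra of metric graphs. We let the Fenchel--Nielsen coordinates play the role of the potential.

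We turn to the precise setting. Consider a chain of \emph{cells} $C_n$, $n\in\Z$, where $C_n$ is a torus with two boundary circles $\gamma_n$ and $\gamma_{n+1}$. Two further curves $\alpha_n,\beta_n$ cut $C_n$ into pairs of pants bounded by $\gamma_n,\alpha_n,\beta_n$ and by $\alpha_n,\beta_n,\gamma_{n+1}$.

\begin{definition}
For bounded $\tau:\Z\to\R^6$, the ladder $Y_\tau$ is the hyperbolic surface $\bigcup_n C_n$ in which $\gamma_n,\alpha_n,\beta_n$ are geodesics whose logarithmic lengths and twists {\rm (}counted in full turns{\rm )} are the entries of $\tau(n)$. The spectrum of the Laplacian $\Delta\ge0$ in $L^2(Y_\tau)$ is denoted by $\Sigma(\tau)$.
\end{definition}

Every ladder is complete, and its injectivity radius is bounded below. If $\tau$ is $p$-periodic, the shift by $p$ cells is an isometry, and the quotient $X_{\tau,p}$ is a closed surface of genus $p+1$. All closed orientable hyperbolic surfaces arise in this way.

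\begin{definition}
$\LP$ is the closure of the set of periodic sequences in $\ell^\infty(\Z,\R^6)$. A non-empty closed subset of $\R$ is called a Cantor set if it has neither interior points nor isolated points.
\end{definition}

Our main result reads as follows.

\begin{theorem}\label{t.main}
There is a residual set $\mathcal F\subset\LP$ such that, for every $\tau\in\mathcal F$, the spectrum $\Sigma(\tau)$ is a Cantor set of zero Hausdorff dimension. In particular, $Y_\tau$ has no absolutely continuous spectrum.
\end{theorem}

Thus every closed orientable hyperbolic surface has an infinite cyclic cover whose spectrum becomes zero-dimensional after an arbitrarily small deformation within curvature $-1$.

The main work lies in opening a gap at a given energy. A cell has only six parameters, whereas we have no bound on the number of propagating waves as the energy grows, and no way to tell whether a given wave responds to these parameters to first order. We argue indirectly. If no small change in the length of $\gamma_0$ caused reflection, then by analyticity no large change would. This is impossible, since a very short geodesic does reflect. A sparse periodic array of weak reflectors then lowers the number of propagating waves, and we repeat this until none is left.

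This argument disregards a countable set of energies. To exclude isolated points we need a statement about every energy, which we record separately.

\begin{theorem}\label{t.gap}
For every $\lambda>0$, there is a constant sequence $\tau$ with $\lambda\notin\Sigma(\tau)$.
\end{theorem}

Together, the two theorems answer the questions about closed surfaces.

\begin{coro}\label{c.closed}
Every $\lambda>0$ can be gapped. In fact, there are a closed set $K\subset[0,\infty)\setminus\{\lambda\}$ of zero Hausdorff dimension and closed hyperbolic surfaces $X_j$, with genus tending to infinity and systole bounded below, such that all eigenvalues of all $X_j$ lie in $K$.
\end{coro}

\section{Preliminaries}

\subsection{Deformations of Ladders}

For background on pairs of pants, collars and Fenchel--Nielsen coordinates, see \cite[Chapters 3, 4, 6]{bu}. We parametrize the boundary circles of the cells by $\R/\Z$ with constant speed and build the twist about $\gamma_n$ into the left boundary of $C_n$. Then $C_n$ depends only on $(\tau(n),\tau(n+1))\in\R^{12}$, and consecutive cells are glued by matching parameters.

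\begin{lemma}\label{l.triv}
For $b\in\R^{12}$ near a given $b_0$, there are bi-Lipschitz maps from the cell with parameter $b_0$ onto the cell with parameter $b$ that respect the boundary parametrizations, reduce to the identity for $b=b_0$, and are such that the pulled back metric is a real-analytic function of $b$ with values in $L^\infty$.
\end{lemma}

\begin{proof}
The cell is the quotient of a convex region by a Fuchsian group whose generators are analytic in $b$. Take a geodesic triangulation for $b=b_0$ and one lift of each vertex. As $b$ varies, keep the lifts of interior vertices fixed, let boundary vertices keep their parameter, and extend equivariantly. For $b$ near $b_0$ we obtain a geodesic triangulation with the same combinatorics and analytic edge lengths. Parametrize each triangle by sending $(x,y)\in[0,1]^2$ to the point at fraction $x$ of the geodesic from a chosen vertex to the point at fraction $y$ of the opposite side. In the coframe $dx,\,x\,dy$, the metric is positive definite and jointly analytic in $(x,y,b)$ on the closed square. All edges have constant speed, so the resulting maps fit together.
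\end{proof}

We use these maps to compare functions on nearby ladders. Put
$$
Q_\lambda(u,v)=\int(\nabla u\cdot\nabla\bar v-\lambda u\bar v)\,dA.
$$
On any complete surface, the spectral theorem gives
\begin{equation}\label{e.infsup}
\inf_{\|u\|_{H^1}=1}\ \sup_{\|v\|_{H^1}=1}|Q_\lambda(u,v)|=\inf_{\mu\in\sigma(\Delta)}\frac{|\mu-\lambda|}{1+\mu}.
\end{equation}
If $\tau_j\to\tau$ in $\ell^\infty$, then Lemma~\ref{l.triv}, applied on a finite cover of a compact parameter set, yields maps $Y_\tau\to Y_{\tau_j}$ whose bi-Lipschitz constants tend to $1$. Hence \eqref{e.infsup} implies
\begin{equation}\label{e.cont}
\operatorname{dist}(\lambda,\Sigma(\tau_j))\to\operatorname{dist}(\lambda,\Sigma(\tau))\quad\text{locally uniformly in }\lambda\ge0.
\end{equation}

A \emph{solution} will always mean a complex solution of $\Delta u=\lambda u$ with $\lambda$ real. We write $\|u\|_n$ for the norm in $H^1(C_n)$, and call $u$ \emph{bounded} if $\sup_n\|u\|_n<\infty$. By \emph{compactness} we refer to the following consequence of Rellich's theorem and Caccioppoli's inequality. If the metrics converge locally in $L^\infty$ and the energies converge, then solutions that are locally bounded in $H^1$ have a subsequence converging strongly in $H^1_{\rm loc}$ to a solution.

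The next lemma is a standard piece of analytic Fredholm theory.

\begin{lemma}\label{l.anal}
Let $Z\subset\R^d$. Suppose that near each $t_0\in\R^d$ we have $Z=\{t:\ker P(t)\ne0\}$, where $P(t)$ is a real-analytic family of bounded operators from a Banach space to a Hilbert space, and $P(t_0)$ has closed range and finite-dimensional kernel. Then either $Z=\R^d$, or $Z$ is closed and nowhere dense.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the range of $P(t_0)$. For $t$ near $t_0$, the operator $\Pi P(t)$ maps a fixed closed complement of $\ker P(t_0)$ isomorphically onto this range. So $\ker\Pi P(t)$ has a finite analytic basis $v_i(t)$. Near $t_0$, the set $Z$ is the zero set of the Gram determinant of the vectors $P(t)v_i(t)$, which is real-analytic. Thus $Z$ is closed, and so is its interior.
\end{proof}

\subsection{Periodic Ladders}

For solutions $u,v$ on a stretch of consecutive cells, the \emph{flux form} is
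$$
[u,v]=\frac1i\int(\bar v\nabla u-u\nabla\bar v)\cdot\nabla\chi\,dA,
$$
where $\chi$ is a Lipschitz function passing from $0$ on the left to $1$ on the right within a compact part of the stretch. By Green's formula, this Hermitian form does not depend on $\chi$. Note that $[\bar u,\bar u]=-[u,u]$.

Let $\tau$ be $p$-periodic, and let $Su$ be the composition of $u$ with the shift $C_n\to C_{n+p}$. We recall some Floquet theory; see \cite{ku}. We have $\Sigma(\tau)=\bigcup_k\sigma(\Delta_k)$, where $\Delta_k$ is the Laplacian on functions with $Su=e^{ik}u$. Its eigenfunctions are called \emph{Bloch waves}. Since $\Delta_0$ is the Laplacian of $X_{\tau,p}$, the eigenvalues of $X_{\tau,p}$ lie in $\Sigma(\tau)$. Choose a smooth real $\xi$ with $S\xi=\xi+1$. The substitution $u=e^{ik\xi}w$ turns $\Delta_k$ into the operator on $X_{\tau,p}$ with form $\int|\nabla w+ikw\nabla\xi|^2$. By Rellich's theorem \cite[Theorem VII.3.9]{ka}, its eigenvalues $\mu_j(k)$ and an orthonormal basis of eigenfunctions can be chosen real-analytic in $k\in\R$.

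Call $\lambda$ \emph{regular} if it is not a critical value of any $\mu_j$, and is not of the form $\mu_i(k)=\mu_j(k)$ with $\mu_i\not\equiv\mu_j$. All but countably many $\lambda$ are regular. Let $E=E(\tau,\lambda)$ be the space of bounded solutions on $Y_\tau$.

\begin{prop}\label{p.floq}
We have $E=0$ if and only if $\lambda\notin\Sigma(\tau)$. If $\lambda$ is regular, then $E$ is finite-dimensional and spanned by Bloch waves. In this case the eigenspaces of $S$ in $E$ are mutually orthogonal for the flux form, and this form is definite on each of them.
\end{prop}

\begin{proof}
Let $\lambda$ be regular. Then $F=\{k\in\R/2\pi\Z:\lambda\in\sigma(\Delta_k)\}$ is finite. Take $u\in E$, $w\in C_c^\infty(Y_\tau)$, and a smooth function $f$ on the unit circle that vanishes near $e^{iF}$. The Floquet decomposition gives $f(S)w=(\Delta-\lambda)w'$, where the transform of $w'$ is smooth in $k$, so that $w'$ decays faster than any power. Hence $\langle u,f(S)w\rangle=0$. The bounded sequence $\langle S^nu,w\rangle$ therefore has its Fourier transform supported in $F$, and so it is a linear combination of the sequences $e^{ikn}$, $k\in F$. Since $w$ is arbitrary, $\prod_{k\in F}(S-e^{ik})u=0$. Thus $E$ is spanned by finitely many Bloch waves. The first assertion follows as well, since every $\lambda\notin\Sigma(\tau)$ is regular with $F=\emptyset$, and Bloch waves are bounded.

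Orthogonality holds because $S$ preserves the flux. All branches through a point $(k,\lambda)$ coincide with one function $\mu$, and $\mu'(k)\ne0$. Differentiating the quadratic form in $k$ gives $[u,u]=\mu'(k)\int_{X_{\tau,p}}|u|^2$ on the corresponding eigenspace.
\end{proof}

For regular $\lambda$ we write $E=E_+\oplus E_-$, where $E_\pm$ is the sum of the eigenspaces on which the flux has sign $\pm$. Complex conjugation exchanges $E_+$ and $E_-$. We fix a Hilbert norm $|\cdot|$ on $E$ for which $S$ is unitary. If $u$ is a solution on a stretch of cells of $Y_\tau$, its \emph{propagating part} $c(u)\in E$ is defined by
$$
[c(u),\psi]=[u,\psi]\quad\text{for all }\psi\in E.
$$
Then $c(Su)=Sc(u)$, and $c(u)=u$ for $u\in E$. Moreover, $|c(u)|\le C\|u\|_n$ for every cell $C_n$ of the stretch.

\begin{lemma}\label{l.decay}
Let $K$ be a single regular point or a compact subset of $\R\setminus\Sigma(\tau)$. There is an $L$ such that, for $\lambda\in K$, every solution on $C_{n-L}\cup\dots\cup C_{n+L}$ with $c(u)=0$ satisfies
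$$
\|u\|_n\le\tfrac12\max_{|m-n|\le L}\|u\|_m.
$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $L\to\infty$. Normalize the maximum to be $1$ and translate so that $0\le n<p$. By compactness we obtain a non-zero $u\in E$, for some $\lambda\in K$, with $u=c(u)=0$.
\end{proof}

Applying the lemma to $u-c(u)$, we obtain two facts for regular $\lambda$.
\begin{enumerate}
\item[(D1)] If $u$ is a bounded solution on a finite or half-infinite stretch of $Y_\tau$, then $\sup_n\|u\|_n$ is at most $C$ times the maximum of $\|u\|_n$ over the $L$ outermost cells at the finite ends. The constant does not depend on the stretch.
\item[(D2)] If the stretch is half-infinite, then $u-c(u)$ decays exponentially, and hence $[u,u]=[c(u),c(u)]$.
\end{enumerate}

\subsection{Thin Necks}

By the collar lemma, a simple closed geodesic of length $\ell<1$ is the core of an embedded \emph{neck}
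$$
d\rho^2+\ell^2\cosh^2\!\rho\,d\theta^2,\qquad \theta\in\R/\Z,\quad|\rho|\le T,\quad\ell\cosh T=1.
$$
Let $s$ be the distance from one of its two ends. As $\ell\to0$, the metric converges locally in $s$ to the cusp metric $ds^2+e^{-2s}d\theta^2$. If the other Fenchel--Nielsen coordinates are kept fixed, the rest of the surface converges along with it, in the bi-Lipschitz sense on compact sets, to a surface with two new cusps.

Let $u_0(\rho)$ be the mean over $\theta$ of a solution $u$ on the neck. Then $v=(\ell\cosh\rho)^{1/2}u_0$ satisfies
\begin{equation}\label{e.pt}
-v''+\frac{v}{4\cosh^2\rho}=\Big(\lambda-\frac14\Big)v.
\end{equation}
For $\lambda=1/4+r^2$ with $r>0$, the scattering matrix of this equation on the line is a unitary matrix
\begin{equation}\label{e.psi}
\Psi=\begin{pmatrix}\rr&\tm\\ \tm&\rr\end{pmatrix},\qquad|\tm|=\tanh\pi r<1,\qquad\rr\ne0;
\end{equation}
see \cite[\S25, Problem 4]{ll}. We say that a solution on a cusp has \emph{amplitudes} $A,B$ if it equals
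$$
e^{s/2}(Ae^{irs}+Be^{-irs})+u^\perp,
$$
where $u^\perp\in H^1$ has mean zero on each horocycle. Its flux in the direction of increasing $s$ is then $2r(|A|^2-|B|^2)$. Indeed, the flux of a solution in $H^1$ is both constant and integrable in $s$, so it vanishes.

\begin{lemma}\label{l.neck}
Let $\lambda>0$, $\lambda\ne1/4$. There is an $s_1$ with the following property. Suppose $u_j$ are solutions on necks with $\ell_j\to0$ that are bounded in $H^1$ on both end pieces $\{s\le s_1\}$. Then a subsequence converges locally, at each end, to a solution on the cusp. \\
(i). If $\lambda<1/4$, both limits belong to $H^1$. \\
(ii). If $\lambda=1/4+r^2$ and $e^{2irT_j}=\zeta$ for all $j$, then $\int_{s\le R}|u_j|^2\le C(1+R)$, and the amplitudes of the limits at the left and right ends satisfy
$$
\begin{pmatrix}B_-\\ B_+\end{pmatrix}=\zeta\,\Psi\begin{pmatrix}A_-\\ A_+\end{pmatrix}.
$$
\end{lemma}

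\begin{proof}
The circle at distance $s\le T$ from an end has length at most $2e^{-s}$. Choose $s_1$ so large that, at distance at least $s_1-1$ from both ends, the first positive eigenvalue of each circle exceeds $2\lambda+1$. There $Q_\lambda$ is coercive on functions of mean zero. Testing the equation for $u_j^\perp=u_j-(u_j)_0$ against $u_j^\perp$ times a cutoff shows that $u_j^\perp$ is bounded in $H^1$ on the whole neck.

The corresponding solutions $v_j$ of \eqref{e.pt} have bounded Cauchy data at both ends. If $\lambda=1/4-\kappa^2$ with $\kappa>0$, the maximum principle gives $|v_j(\rho)|\le Ce^{-\kappa(T_j-|\rho|)}$, and (i) follows. If $\lambda=1/4+r^2$, extend $v_j$ to a solution on $\R$. As $\rho\to\pm\infty$, it is asymptotic to
$$
A_{\pm,j}\,e^{ir(T_j-|\rho|)}+B_{\pm,j}\,e^{-ir(T_j-|\rho|)},
$$
with an error in $C^1$ of order $(|A_{\pm,j}|+|B_{\pm,j}|)e^{-2|\rho|}$. So these coefficients, and $\sup|v_j|$, are bounded in $j$. The matrix $\Psi$ maps the incoming coefficients $e^{irT_j}A_{\pm,j}$ to the outgoing ones $e^{-irT_j}B_{\pm,j}$. Passing to a subsequence gives (ii).
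\end{proof}

\section{Proof of the Theorems}

We begin with two lemmas that will open the gaps. Fix a $p$-periodic $\tau$ and a regular $\lambda$. For $t\in\R$, let $Y^t$ be the ladder obtained from $Y_\tau$ by multiplying the length of the single geodesic $\gamma_0$ by $e^t$. We call this modification a \emph{defect}. Let $E^t$ be the space of bounded solutions on $Y^t$. Each $v\in E^t$ has two propagating parts $c_-(v),c_+(v)\in E$, computed on the cells with $n\le-2$ and $n\ge2$, respectively. We call $t$ \emph{transparent} if some non-zero $v\in E^t$ has both $c_-(v)\in E_+$ and $c_+(v)\in E_+$.

\begin{lemma}\label{l.reflect}
There is a countable set $\mathcal N(\tau)$ such that every $\lambda\in[0,\infty)\setminus\mathcal N(\tau)$ is regular and has a closed nowhere dense set of transparent $t$.
\end{lemma}

\begin{proof}
As $t\to-\infty$, the ladder $Y^t$ breaks into two complete surfaces $Y_-$ and $Y_+$, each with one cusp. Let $\mathcal N(\tau)$ consist of $0$, $1/4$, the non-regular points, and the $L^2$-eigenvalues of $Y_\pm$. Fix $\lambda$ outside this set.

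We first check that Lemma~\ref{l.anal} applies. Near a given $t_0$, identify the surfaces $Y^t$ by Lemma~\ref{l.triv}. Let $\mathcal B$ be the space of $v\in H^1_{\rm loc}$ with finite norm $\sup_n\|v\|_n$ that are solutions in the interiors of the stretches $n\le-2$ and $n\ge2$ and satisfy $c_\pm(v)\in E_+$. This is a Banach space independent of $t$. Let $P(t)v$ be the functional $Q_\lambda(v,\cdot)$, taken in the metric of $Y^t$, on $H^1_0(C_{-2}\cup\dots\cup C_2)$. Then $P(t)$ is analytic, and $t$ is transparent exactly when $\ker P(t)\ne0$. By (D1) and Caccioppoli's inequality,
$$
\sup_n\|v\|_n\le C\|P(t_0)v\|+C\sum_{|n|\le L+3}\|v\|_{L^2(C_n)}.
$$
The last term is a compact seminorm on $\mathcal B$, so $P(t_0)$ has closed range and finite-dimensional kernel. It therefore suffices to find one $t$ that is not transparent.

Suppose there is none. Take any $t_j\to-\infty$ and corresponding solutions $v_j$. Normalize $v_j$ in $H^1$ on the union of the cells with $|n|\le L+2$, with the points of the neck at distance more than $s_1$ from both ends removed. By (D1) and Lemma~\ref{l.neck}, the $v_j$ are locally bounded outside this set too. By compactness, a subsequence converges to a pair of solutions $v_\pm$ on $Y_\pm$, not both zero. They are bounded on the cells with $|n|\ge2$, and their propagating parts lie in $E_+$.

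If $\lambda<1/4$, then $v_\pm$ belongs to $H^1$ on the cusp, so its flux is zero. Since the flux is positive definite on $E_+$, (D2) shows that $c(v_\pm)=0$ and $v_\pm\in L^2(Y_\pm)$. This contradicts $\lambda\notin\mathcal N(\tau)$.

Now let $\lambda=1/4+r^2$. Consider the linear space of all solutions $w$ on $Y_-$ that are bounded on the left, have $c(w)\in E_+$, and have amplitudes $A_-,B_-$ in the cusp. By (D2),
$$
2r(|A_-|^2-|B_-|^2)=[c(w),c(w)]\ge0.
$$
If $A_-=0$, then $B_-=0$ and $c(w)=0$, so $w\in L^2$ and hence $w=0$. Thus $w$ is determined by $A_-$, and $B_-=z_-A_-$ for a constant $z_-$. In the same way, the analogous solutions on $Y_+$ are determined by $B_+$, and $A_+=z_+B_+$. The constants $z_\pm$ do not depend on the sequence $t_j$.

Given $\zeta$ with $|\zeta|=1$, we may choose $t_j$ so that $e^{2irT_j}=\zeta$. By Lemma~\ref{l.neck}, the limit then provides a non-zero solution $(A_-,B_+)$ of
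$$
z_-A_-=\zeta(\rr A_-+\tm z_+B_+),\qquad B_+=\zeta(\tm A_-+\rr z_+B_+).
$$
The determinant must vanish, that is,
$$
z_+(\rr^2-\tm^2)\,\zeta^2-\rr(1+z_-z_+)\,\zeta+z_-=0.
$$
As $\zeta$ is arbitrary, we get $z_-=0$ and then $\rr=0$, contrary to \eqref{e.psi}.
\end{proof}

Let $\mathcal P$ be the set of periodic sequences with rational entries. It is countable and dense in $\LP$. Using the minimal period of each sequence, we define the countable set
$$
\mathcal N=\bigcup_{\tau\in\mathcal P}\mathcal N(\tau).
$$

\begin{lemma}\label{l.reduce}
Let $\tau\in\mathcal P$ and $\lambda\in\Sigma(\tau)\setminus\mathcal N$. Then there are $\tau'\in\mathcal P$ arbitrarily close to $\tau$ with $\dim E(\tau',\lambda)<\dim E(\tau,\lambda)$.
\end{lemma}

\begin{proof}
For small $t$, the maps $c_\pm:E^t\to E$ are injective. Indeed, suppose $t_j\to0$, and $v_j\in E^{t_j}$ satisfy $\sup_n\|v_j\|_n=1$ and, say, $c_-(v_j)=0$. By compactness, a subsequence converges to some $v\in E$ with $c(v)=0$, so $v=0$. But (D1) bounds $\max_{|n|\le L+2}\|v_j\|_n$ from below.

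By Lemma~\ref{l.reflect}, we can fix an arbitrarily small rational $t$ that is not transparent and for which $c_\pm$ are injective.

\begin{claim}\label{c.word}
There is an $M\in\mathrm{GL}(E)$ with $c_+=Mc_-$ on $E^t$, and there are integers $m\ge1$ and $a_1,\dots,a_m\ge0$, such that
$$
G=S^{a_m}M\cdots S^{a_1}M
$$
has an eigenvalue off the unit circle.
\end{claim}

\begin{proof}
If $\dim E^t<\dim E$, extend $c_+c_-^{-1}$ to an invertible map $M$ with $|\det M|\ne1$, and take $G=M$.

Otherwise $M=c_+c_-^{-1}$ is defined on all of $E$, and it preserves the flux by (D2). Since $E_+\ne0$ and $t$ is not transparent, $ME_+\ne E_+$. Let $\mathcal G$ be the semigroup generated by $S$ and $M$. Each of its elements is a power of $S$ or is conjugate to a product of the stated form. Suppose, then, that all eigenvalues of all elements of $\mathcal G$ have modulus one.

An $S$-invariant subspace is a sum of subspaces of eigenspaces of $S$, so the flux is non-degenerate on it by Proposition~\ref{p.floq}. Hence every $\mathcal G$-invariant subspace has an invariant complement, and $E$ is a direct sum of irreducible subspaces $W$. By Burnside's theorem, $\mathrm{End}(W)$ has a basis of restrictions of elements $g_i\in\mathcal G$. Since $|\operatorname{tr}_W(gg_i)|\le\dim W$ for all $g\in\mathcal G$, the semigroup is bounded. Its closure is a compact subsemigroup of the isometry group of the flux form, and therefore a compact group.

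Choose an invariant inner product and write $[u,v]=\langle Ju,v\rangle$. The self-adjoint operator $J$ commutes with $S$ and $M$. Its positive and negative spectral subspaces are thus spanned by eigenvectors of $S$, so they are contained in $E_+$ and $E_-$, respectively, and must equal them. This gives $ME_+=E_+$, a contradiction.
\end{proof}

Extend $a_j$ to an $m$-periodic sequence. Let $N\to\infty$ along a sequence for which $S^N\to I$ on $E$, and define $x_0=0$ and $x_j-x_{j-1}=N+a_j$ for $j\in\Z$. Let $\tau_N$ be obtained from $\tau$ by placing the defect $t$ at each geodesic $\gamma_{px_j}$. Then $\tau_N\in\mathcal P$ has period $px_m$, and $\|\tau_N-\tau\|_\infty=|t|$. We show that $\tau'=\tau_N$ works for large $N$.

For $u\in E(\tau_N,\lambda)$, translate the $j$-th defect to the origin, and let $c_j^-$ and $c_j^+$ be the propagating parts of the translate on the stretches immediately to the left and right of it. Since the flux is constant along each stretch, we have the exact relation
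\begin{equation}\label{e.free}
c_j^-=S^{N+a_j}c_{j-1}^+.
\end{equation}
Put $b_j=\max\{\|u\|_n:|n-px_j|\le L+2\}$ and $b_j^*=b_{j-1}+b_j+b_{j+1}$. By (D1), $\|u\|_n\le Cb_j^*$ for $px_{j-1}\le n\le px_{j+1}$. Choose $C_0$ such that $\sup_n\|v\|_n\le C_0|c_-(v)|$ on $E^t$. There are $\e_N\to0$, independent of $u$ and $j$, such that
\begin{equation}\label{e.defect}
|c_j^+-Mc_j^-|\le\e_Nb_j^*,\qquad b_j\le C_0|c_j^-|+\e_Nb_j^*.
\end{equation}
Otherwise we could normalize $b_j^*=1$, translate, and use compactness to find $v\in E^t$ with $c_+(v)\ne Mc_-(v)$ or $\sup_n\|v\|_n>C_0|c_-(v)|$.

Let $D=2\max(\|M\|,\|M^{-1}\|)$ and $\beta=\sup_jD^{-|j|}b_j<\infty$, so that $b_j^*\le3D^{|j|+1}\beta$. Put $y_j=D^{-|j|}|c_j^-|$. By \eqref{e.free} and the first inequality in \eqref{e.defect},
$$
y_{\pm(j+1)}\le\tfrac12y_{\pm j}+C\e_N\beta\qquad(j\ge0).
$$
Hence $y_j\le|c_0^-|+2C\e_N\beta$ for all $j$. The second inequality in \eqref{e.defect} now gives $\beta\le2C_0|c_0^-|$ for large $N$. In particular, $u\mapsto c_0^-$ embeds $E(\tau_N,\lambda)$ in $E$. Using \eqref{e.free} and \eqref{e.defect} $m$ times, we also get
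$$
|c_m^--Gc_0^-|\le o(1)\,|c_0^-|.
$$

Suppose the embedding were onto for infinitely many $N$. Translation by the period of $\tau_N$ would then be conjugate to the map $c_0^-\mapsto c_m^-$ on $E$, which tends to $G$. This translation preserves the norm $\sup_n\|u\|_n$, so its eigenvalues have modulus one. The same would hold for $G$, contrary to Claim~\ref{c.word}.
\end{proof}

\begin{remark}
For $2\times2$ transfer matrices, gaps were opened by finding a hyperbolic element in a semigroup in \cite{efgl}. The passage from small to large defects is in the spirit of the use of Zariski closures by Gol'dsheid and Margulis \cite{gm}.
\end{remark}

We are ready for the main result.

\begin{proof}[Proof of Theorem~\ref{t.main}]
For $\alpha,\e,\Lambda>0$, let $\mathcal O(\alpha,\e,\Lambda)$ be the set of $\tau\in\LP$ such that $\Sigma(\tau)\cap[0,\Lambda]$ has a countable cover by open intervals $I$ with $\sum|I|^\alpha<\e$. This set is open by \eqref{e.cont}. To see that it is dense, fix $\tau\in\mathcal P$ and $\delta>0$.\\[1mm]
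\noindent\textit{Construction 1.} We find a finite family near $\tau$ whose gaps cover most of $[0,\Lambda]$. Cover $\mathcal N$ by open intervals with $\sum|I|^\alpha<\e/2$, and let $K$ be the compact set that remains when they are removed from $[0,\Lambda]$. We may assume $K\ne\emptyset$. For $\lambda\in K$, at most $\dim E(\tau,\lambda)$ applications of Lemma~\ref{l.reduce} lead to a sequence $\tau'\in\mathcal P$ with $\|\tau'-\tau\|_\infty<\delta$ and $E(\tau',\lambda)=0$, that is, $\lambda\notin\Sigma(\tau')$. Since $K$ is compact, there are $\tau^{(1)},\dots,\tau^{(m)}\in\mathcal P$ and compact sets $K_1,\dots,K_m$ with
$$
\|\tau^{(i)}-\tau\|_\infty<\delta,\qquad K=K_1\cup\dots\cup K_m,\qquad K_i\cap\Sigma(\tau^{(i)})=\emptyset.
$$
\noindent\textit{Construction 2.} Following \cite{a,dg}, we concatenate the members of this family. Let $q$ be a common period. For large $N$, let $\hat\tau_N$ be the sequence of period $P=mNq$ given by
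$$
\hat\tau_N(n)=\tau^{(i)}(n)\quad\text{for }(i-1)Nq\le n<iNq,\quad1\le i\le m.
$$
Then $\|\hat\tau_N-\tau\|_\infty<\delta$.

\begin{claim}\label{c.thin}
There are $C,c>0$, independent of $N$, such that for large $N$ the set $\Sigma(\hat\tau_N)\cap K$ is covered by $CN$ intervals of length $Ce^{-cN}$.
\end{claim}

\begin{proof}
Let $\lambda\in\Sigma(\hat\tau_N)\cap K_i$. Take a Bloch wave $u$ with multiplier $e^{ik}$ and $H^1$-norm $1$ over one period. All cells of the $i$-th block, except perhaps the last, are cells of $Y_{\tau^{(i)}}$. Iterating Lemma~\ref{l.decay}, we find $\|u\|_{n_0}\le Ce^{-cN}$ for a cell $C_{n_0}$ in the middle of this block.

View $X=X_{\hat\tau_N,P}$ as $C_{n_0}\cup\dots\cup C_{n_0+P-1}$ with the two ends identified. Let $\chi$ be a Lipschitz function that passes from $0$ to $1$ across $C_{n_0}$ and equals $1$ on the other cells, and put $f=e^{ik}(1-\chi)+\chi$. Then $fu\in H^1(X)$, and its norm tends to $1$. For $v\in H^1(X)$, the function $\bar fv$ satisfies the same quasi-periodic boundary condition as $u$, so $Q_\lambda(u,\bar fv)=0$. As $f=1$ outside $C_{n_0}$,
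$$
|Q_\lambda(fu,v)|=|Q_\lambda(fu,v)-Q_\lambda(u,\bar fv)|\le Ce^{-cN}\|v\|_{H^1}.
$$
By \eqref{e.infsup}, $\lambda$ is within $Ce^{-cN}$ of an eigenvalue of $X$. The $P$ cells of $X$ are taken from a finite list that does not depend on $N$. By Neumann bracketing, $X$ has at most $CN$ eigenvalues in $[0,\Lambda+1]$.
\end{proof}

Since $CN(Ce^{-cN})^\alpha\to0$, we have $\hat\tau_N\in\mathcal O(\alpha,\e,\Lambda)$ for large $N$. Thus $\bigcap_{j\ge1}\mathcal O(1/j,1/j,j)$ is a dense $G_\delta$ subset of the complete space $\LP$. For its elements, every bounded part of $\Sigma(\tau)$ has $\alpha$-dimensional Hausdorff measure zero for every $\alpha>0$. So $\dim_H\Sigma(\tau)=0$.

It remains to exclude isolated points. The point $0$ is never isolated, since it would be an eigenvalue, and $Y_\tau$ has infinite area. The following claim, applied to all intervals with rational endpoints, finishes the proof. It relies on Theorem~\ref{t.gap}, whose proof below is independent of the present one.

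\begin{claim}\label{c.perfect}
For every open interval $I\subset(0,\infty)$, the set of $\tau\in\LP$ for which $\Sigma(\tau)\cap I$ is a single point is nowhere dense.
\end{claim}

\begin{proof}
By \eqref{e.cont}, having at least one point of the spectrum in $I$ is an open condition, and so is having at least two. If the claim fails, there is therefore an open ball $\mathcal U\subset\LP$ on which $\Sigma(\tau)\cap I=\{\lambda(\tau)\}$.

Let $\tau,\tau'\in\mathcal U$ be periodic. A periodic sequence that agrees alternately with $\tau$ and $\tau'$ on long blocks belongs to $\mathcal U$. Compactly supported approximate eigenfunctions show that its spectrum comes arbitrarily close to both $\lambda(\tau)$ and $\lambda(\tau')$ as the blocks grow. Hence $\lambda(\tau)$ has the same value $\lambda$ for all periodic $\tau\in\mathcal U$.

Choose $p$ such that $\mathcal U$ contains $p$-periodic sequences. For these, the band through the isolated point $\lambda$ is constant, so $\lambda$ is an eigenvalue of $X_{\tau,p}$. This holds on an open subset of $\R^{6p}$. Lemmas~\ref{l.triv} and~\ref{l.anal}, applied to $Q_\lambda$ on $H^1(X_{\tau,p})$, show that it holds on all of $\R^{6p}$. In particular, $\lambda\in\Sigma(\tau)$ for every constant $\tau$, contrary to Theorem~\ref{t.gap}.
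\end{proof}

This completes the proof of Theorem~\ref{t.main}.
\end{proof}

\begin{remark}
The spectral measures of $Y_\tau$, $\tau\in\mathcal F$, are singular. We do not decide whether they have atoms.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t.gap}]
The case $0<\lambda\le1/4$ follows from known results. Take a pair of pants whose three boundary geodesics have the same length, so small that its first Dirichlet eigenvalue $\mu$ is less than $\lambda$. Otal and Rosas \cite{or} proved that a closed hyperbolic surface of genus $g$ has at most $2g-2$ eigenvalues in $[0,1/4]$. Applied to the double of the pants, this shows that the second Neumann eigenvalue $\nu$ exceeds $1/4$. For a ladder of period one made of such pants, bracketing places two eigenvalues of each $\Delta_k$ in $[0,\mu]$ and all others in $[\nu,\infty)$.

Now let $\lambda=1/4+r^2$ with $r>0$. Fix a complete hyperbolic torus $(W,g)$ with two cusps. In each cusp, use coordinates $x\in\R/\Z$ and $y=e^s\ge1$, so that $g=(dx^2+dy^2)/y^2$. For $h\ge8$, cut both cusps at $y=h$ and glue the two horocycles. The result is a closed Riemann surface $X_h$ of genus two. Let $g_h=e^{2\varphi_h}g$ be its hyperbolic metric. The infinite cyclic cover $Y_h$ obtained by cutting along the seam is a ladder with constant $\tau$. We shall find $h$ with $\lambda\notin\sigma(Y_h)$.\\[1mm]
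\noindent\textit{Step 1. The conformal factor.} Precise expansions of $g_h$ are due to Wolpert and to Obitsu and Wolpert \cite{wo,ow}. We need only rough bounds, which we prove directly. Let $\Delta_g\ge0$ be the Laplacian of $g$, and let $\delta_h$ be the measure $dx$ on the seam. The curvature equation is
\begin{equation}\label{e.curv}
(\Delta_g\varphi_h+e^{2\varphi_h}-1)\,dA_g=\frac2h\,\delta_h.
\end{equation}
Testing against the negative part of $\varphi_h$ gives $\varphi_h\ge0$. So $\varphi_h$ is subharmonic off the seam. The two truncated cusps form a flat cylinder of circumference $1$ and height $2h-2$, and the Schwarz lemma for this cylinder gives $e^{\varphi_h}\le\pi h/(2h-2)\le\pi$ on the seam. Consequently,
$$
g\le g_h\le\pi^2g,\qquad2\varphi_h\le e^{2\varphi_h}-1\le12\varphi_h.
$$
Let $\psi=(y^4-y^{-3})/(8h^4)$ in both cusps and $\psi=0$ elsewhere. Then
$$
(\Delta_g+12)\psi\,dA_g\le\frac2h\,\delta_h\le(\Delta_g+12)\varphi_h\,dA_g,
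$$
so $\varphi_h\ge\psi$. Fix a point $o$ with $y(o)=2$, and put $w_h=(e^{2\varphi_h}-1)/\varphi_h(o)$. The last bound and Harnack's inequality, applied along chains of discs of fixed radius in the universal cover of $W$, give
\begin{equation}\label{e.harnack}
\varphi_h(o)\ge h^{-4},\qquad C^{-1}y^{-C}\le w_h\le Cy^C\quad\text{for }y\le h/2.
\end{equation}
Here we set $y=1$ outside the cusps.

Integrating \eqref{e.curv} gives $\int\varphi_h\,dA_g\le1/h$. Hence $g_h\to g$ smoothly on compact subsets of $W$ as $h\to\infty$. The geodesic homotopic to the seam has length at most $\pi/(2h-2)$, again by the Schwarz lemma, and this length is continuous in $h$. The two ends of its neck converge to the two cusps of $W$. So for any $\zeta$ with $|\zeta|=1$, we can choose $h_j\to\infty$ such that $e^{2irT_j}=\zeta$.\\[1mm]
\noindent\textit{Step 2. The choice of $\zeta$.} Suppose a solution on $W$ has amplitudes in both cusps, and collect them in vectors $A,B\in\C^2$. The total flux into the cusps is zero, so $|A|=|B|$. Hence there is a unitary matrix $\Phi$ such that $A=\Phi B$ for all such solutions. Put
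$$
\Psi_k=\begin{pmatrix}\rr&\tm e^{-ik}\\ \tm e^{ik}&\rr\end{pmatrix}.
$$
The determinant $e^{2i\eta}$ of the unitary matrix $\Psi_k\Phi$ does not depend on $k$. If $\pm e^{i\eta}$ is an eigenvalue, then the trace is $\pm2e^{i\eta}$. But any two values of the trace differ by at most $4|\tm|<4$. So one of the two numbers $\pm e^{i\eta}$ is not an eigenvalue for any $k$. Let $\zeta$ be its inverse, and choose $h_j$ as in Step~1.

Suppose $\lambda\in\sigma(Y_{h_j})$ for all $j$. Let $u_j$ be Bloch waves with multipliers $e^{ik_j}$, viewed on the fundamental domain $\{y\le h_j\}\subset W$. Normalize them in $H^1$ on the complement of the points of the necks at distance more than $s_1$ from both ends. By Lemma~\ref{l.neck} and compactness, along a subsequence $k_j\to k$ and $u_j$ converges to a non-zero solution $u$ on $W$. A neck of $Y_{h_j}$ joins the second cusp of one fundamental domain to the first cusp of the next, so the amplitudes of $u$ satisfy
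$$
B=\zeta\Psi_kA=\zeta\Psi_k\Phi B.
$$
Thus $A=B=0$, and $u$ is a cusp form. By its Fourier expansion, $u$ and $\nabla u$ are $O(e^{-\pi y})$.\\[1mm]
\noindent\textit{Step 3. Excluding the cusp form.} By conformal invariance, $\Delta_gu_j=\lambda e^{2\varphi_{h_j}}u_j$ for $y<h_j$. Since $g\le g_h\le\pi^2g$, Lemma~\ref{l.neck}(ii) gives
\begin{equation}\label{e.log}
\int_{y\le R}|u_j|^2\,dA_g\le C\log R\qquad(2\le R\le h_j).
\end{equation}
Let $\chi_j=\chi(y/h_j)$, where $\chi$ is smooth, equals $1$ on $[0,1/4]$ and vanishes on $[1/2,\infty)$. Green's formula yields
$$
\lambda\int(e^{2\varphi_{h_j}}-1)\,u_j\,\chi_j\bar u\,dA_g=\int u_j\,(\Delta_g-\lambda)(\chi_j\bar u)\,dA_g=O(e^{-ch_j}).
$$
Dividing by $\varphi_{h_j}(o)\ge h_j^{-4}$, we obtain $\int w_{h_j}u_j\chi_j\bar u\,dA_g\to0$. By \eqref{e.harnack}, \eqref{e.log}, the decay of $u$ and the local convergence $u_j\to u$, replacing $u_j$ by $u$ changes this integral by $o(1)$. However, \eqref{e.harnack} bounds $\int w_{h_j}\chi_j|u|^2\,dA_g$ from below by a positive constant. This contradiction shows that $\lambda\notin\sigma(Y_{h_j})$ for some $j$.
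\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.closed}]
By Theorem~\ref{t.gap} and \eqref{e.cont}, there is an open ball in $\LP$ on which $\lambda\notin\Sigma(\tau)$. Choose $\tau\in\mathcal F$ in this ball, and $p_j$-periodic $\tau_j\to\tau$ in the same ball with $p_j\to\infty$. The surfaces $X_j=X_{\tau_j,p_j}$ have genus $p_j+1$. By Lemma~\ref{l.triv} they are uniformly bi-Lipschitz to covers of a single surface of genus two, so their systoles are bounded below. Put
$$
K=\Sigma(\tau)\cup\bigcup_j\sigma(X_j).
$$
Each $\sigma(X_j)$ is a closed discrete subset of $\Sigma(\tau_j)$. Hence $\lambda\notin K$, and $K$ is closed by \eqref{e.cont}. Finally, $K\setminus\Sigma(\tau)$ is countable, so $\dim_HK=0$.
\end{proof}

\end{document}
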